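\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Oc{\overline{\Omega}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}

\title{Sharp convergence rates for Helmholtz problems\\ on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Helmholtz solutions can be approximated by point sources or by
Fourier--Bessel series, the counterparts of rational functions and
polynomials. For solutions on an arbitrary Jordan domain that continue to a
larger one, we determine the best possible exponential rate of approximation
from spaces of dimension $n$, uniformly in the wavenumber $k$. The rate is
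given by a nonlinear condenser problem, which reduces to the classical
conformal one when $n\gg k$. Exponential convergence begins at two unknowns
per wavelength along the shortest curve separating the two boundaries. Point
sources with coefficients of size $O(k)$ attain the optimal rate, whereas an
inlet slows Fourier--Bessel series by a factor exponential in its length.
The proofs rest on a Szeg\H{o} formula for an exponentially weighted Green's
function, Carleman estimates, and propagation along rays.
\end{abstract}

\section{Introduction}

Let $u$ be a solution of the Helmholtz equation
\begin{equation}
\Delta u+k^2u=0 \label{helm}
\end{equation}
in a bounded Jordan domain $\Omega\subset\R^2$ with boundary $\Gamma$. Two
ways of representing $u$ numerically have been in use for decades. One is a
Fourier--Bessel series, and the other, the method of fundamental solutions,
is a sum of point sources:
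\begin{equation}
u\approx\sum_{|j|\le m}c_jJ_j(kr)e^{ij\theta},
\qquad
u(x)\approx\sum_{j=1}^n c_jH_0(k|x-y_j|). \label{two}
\end{equation}
Here $H_0$ is the Hankel function of the first kind and the points $y_j$ lie
outside $\Oc$. How many terms are needed, and could some other basis do
better?

For the Laplace equation, the corresponding expansions are polynomials and
rational functions, and the answer comes from potential theory. If an
analytic function continues to a larger Jordan domain $\Omega'$, and the
condenser $K=\Omega'\setminus\Oc$ has conformal modulus $R$, then rational
approximations of degree $n$ converge at the rate $R^{-n}$ \cite{walsh}. No
sequence of linear spaces does better on the whole class of such functions
\cite{erokhin,widom}. Trefethen \cite{tref} combined Walsh's theorem with
the Schwarz function, which determines how large $\Omega'$ may be taken, to
explain why rational functions far outperform polynomials on domains with
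inlets. He pointed out that the same effects are observed for \eqref{helm},
but that a corresponding theory is missing.

If $k$ is held fixed, the classical rates can be transferred by Vekua's
transformation \cite{mhp,vekua}. The constants incurred in this way may grow
exponentially with $k$, however, and computations are usually carried out
with $n$ proportional to $k$. The constants then matter as much as the rate.
Already for concentric disks, the conformal modulus gives the wrong exponent
in this regime.

The main purpose of this paper is to find the right exponent, for every
condenser and every ratio of $n$ to $k$. The rule is to replace the
Dirichlet integral by
\begin{equation}
\int W_k(|\nabla\varphi|)\,dx,\qquad
W_k(s)=\frac1\pi\int_0^s\sqrt{k^2+\sigma^2}\,d\sigma . \label{energy}
\end{equation}
Let $I(t,k)$ be the minimum of \eqref{energy} over functions equal to $t$ on
$\Oc$ and to $0$ outside $\Omega'$. Then the number of basis functions
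necessary and sufficient for accuracy $e^{-t}$ is asymptotically the slope
$\partial I/\partial t$ (Theorem~\ref{main}). No smoothness or convexity is
assumed. For small $s$, $W_k(s)$ is proportional to $s$, so
\eqref{energy} measures the lengths of level curves. This produces an
initial plateau in the convergence curve. For large $s$ it is proportional
to $s^2$, which produces the classical slope (Theorem~\ref{shape}).

We then compare the two expansions \eqref{two}. Point sources attain the
optimal rate, and they do so without exponentially large coefficients. The
same exponent gives the numerical rank of the Hankel kernel across $K$
(Theorem~\ref{sources}). For Fourier--Bessel series, an inlet of aspect
ratio $L$ reduces the exponent by a factor of order $e^{-\pi L}$, at every
frequency (Theorem~\ref{inlet}).

Here is the idea of the proof. Conjugating the Green's operator $G$ by a
weight gives an operator $e^{\varphi}Ge^{-\varphi}$ with exponentially large
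singular values. Conjugation does not change determinants, and this makes it
possible to compute the product of these singular values. Its logarithm is
asymptotically \eqref{energy} (section~\ref{sec:det}). Every weight thus
gives an upper bound for a product of approximation errors. To see that the
minimizing weight loses nothing, we show that the relevant singular
functions cannot be concentrated in the interior of $K$
(section~\ref{sec:two}). Where $\nabla\varphi\ne0$, this follows from a
Carleman estimate, because the Euler--Lagrange equation of \eqref{energy} is
exactly the borderline case of H\"ormander's bracket condition. But the
minimizer may also be constant on open sets, and there waves travel freely
along rays. A topological argument, using the connectedness of the two
plates, shows that no such ray can do harm.

The closest earlier results known to us concern circular or spherical
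geometry, where variables separate. Barnett and Betcke \cite{bb} analyze the
method of fundamental solutions on a disk and formulate conjectures for
analytic domains, which underlie the recent algorithm of Costa \cite{costa}.
Miller, Kuang, and Miller \cite{mkm} explain the decay of coupling strengths
by tunneling from a bounding sphere. The plateau is studied in engineering
as the number of degrees of freedom of a field \cite{bf,gus}, and Engquist
and Zhao \cite{ez} bound the rank of the Helmholtz kernel by powers of $k$.
The Euler--Lagrange equation of \eqref{energy} is the equation for the
imaginary part of a complex eikonal, a subject investigated by Magnanini and
Talenti \cite{mt}. The effect of convexity on the continuation of
high-frequency solutions is treated in \cite{bm,hi}. Sources for individual
techniques are given where they are used.

\section{A condenser problem with a wavenumber}\label{sec:cond}

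Let $\Omega$ and $\Omega'$ be bounded Jordan domains with
$\Oc\subset\Omega'$ and boundaries $\Gamma$ and $\Gamma'$. The {\em plates}
of the condenser $K=\Omega'\setminus\Oc$ are $\Oc$ and
$\R^2\setminus\Omega'$. Solutions of \eqref{helm} are complex-valued, and
whenever we speak of them we assume $k\ge1$. (Any positive lower bound would
do, by scaling.) The best error achievable with $n$ basis functions is the
Kolmogorov width
\begin{equation}
d_n(k)=\inf_{X}\ \sup_u\ \inf_{v\in X}\ \max_{\Oc}|u-v|, \label{width}
\end{equation}
where $X$ ranges over $n$-dimensional subspaces of $C(\Oc)$ and $u$ over
solutions of \eqref{helm} in $\Omega'$ with $|u|\le1$.

A real function is {\em admissible of height} $t\ge0$ if it is an $H^1$
limit of functions in $C_c^\infty(\Omega')$ that equal $t$ near $\Oc$. For
$k\ge0$, let $I(t,k)$ be the minimum of \eqref{energy} over these functions.
The integrand is strictly convex with quadratic growth. Hence the minimizer
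exists and is unique, and $I$ is strictly convex in $t$ with quadratic
growth. We may therefore define
\begin{equation}
T(n,k)=\hbox{the value of $t\ge0$ that maximizes } nt-I(t,k). \label{Tdef}
\end{equation}
We shall repeatedly use the fact that if concave functions on $[0,\infty)$
converge pointwise to $nt-I(t,k)$, their maximizers converge to $T(n,k)$.
Since $|W_k(s)-W_{k'}(s)|\le|k-k'|s/\pi$, it follows in particular that $T$
is continuous. The functions $I$ and $T$ are homogeneous of degrees $2$
and~$1$.

\begin{theorem}[Optimal convergence rate]\label{main}
For any $\Omega$ and $\Omega'$ as above,
\begin{equation}
d_n(k)=\exp\bigl(-T(n,k)+o(n+k)\bigr) \label{rate}
\end{equation}
as $n+k\to\infty$, uniformly for $n\ge0$ and $k\ge1$.
\end{theorem}

The proof is completed in section~\ref{sec:proof}. As a check, take
concentric disks of radii $a<b$. The minimizer is radial, and one finds
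\[
T(n,k)=\int_a^b\Bigl(\frac{n^2}{4r^2}-k^2\Bigr)_+^{1/2}dr ,
\]
in agreement with Debye's asymptotics for $J_{n/2}(kr)$. If $ka<n/2<kb$,
the minimizer is constant outside the caustic $r=n/2k$.

For a general condenser, let $R$ be the modulus, so that $K$ is conformally
equivalent to $1<|z|<R$. Let $\Lambda$ be the infimum of the lengths of
smooth Jordan curves in $K$ that enclose $\Oc$. This is the length of a
string pulled taut around $\Omega$ within $\Omega'$.

\begin{theorem}[Shape of the convergence curve]\label{shape}\leavevmode

{\rm(a)} $T(n,k)>0$ if and only if $n>k\Lambda/\pi$, and in that case
\begin{equation}
T(n,k)\le\tfrac12\log R\,\sqrt{n^2-(k\Lambda/\pi)^2}. \label{hyperbola}
\end{equation}

{\rm(b)} $T(n,k)\sim\frac n2\log R$ as $n/k\to\infty$.

{\rm(c)} If $\psi$ is admissible of height $1$, then $T(n,k)\ge t$ whenever
$n\ge\frac2\pi\int(k|\nabla\psi|+t|\nabla\psi|^2)$.
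\end{theorem}

The factor $\frac12$ arises because a complex harmonic function has both an
analytic and an antianalytic part.

\begin{proof}
Suppose $T=T(n,k)>0$, and let $\varphi$ be the minimizer of height $T$. The
function $\alpha nT-\int W_k(\alpha|\nabla\varphi|)$ is maximal at
$\alpha=1$. Differentiating and applying Minkowski's inequality gives
\[
\pi nT=\int|\nabla\varphi|\sqrt{k^2+|\nabla\varphi|^2}
\ge\Bigl[\Bigl(k\int|\nabla\varphi|\Bigr)^2
+\Bigl(\int|\nabla\varphi|^2\Bigr)^2\Bigr]^{1/2}.
\]
The coarea formula gives $\int|\nabla\varphi|\ge T\Lambda$, and Dirichlet's
principle gives $\int|\nabla\varphi|^2\ge2\pi T^2/\log R$. This proves
$n>k\Lambda/\pi$ and \eqref{hyperbola}. Conversely, if $n>k\Lambda/\pi$,
smoothing the indicator function of the interior of a short curve gives a
$\psi$ of height $1$ with $k\int|\nabla\psi|<\pi n$. Since
$\pi W_k(s)\le ks+s^2/2$, we then have $nt>I(t,k)$ for small $t>0$.

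Part (b) follows from continuity, homogeneity, and $I(t,0)=t^2/\log R$. For
(c), if $T<t$ then $2nt-I(2t,k)<nt-I(t,k)$, and so
$nt<I(2t,k)\le\frac{2t}\pi\int(k|\nabla\psi|+t|\nabla\psi|^2)$.
\end{proof}

We next record some properties of the minimizer. Where $\nabla\psi\ne0$,
let $\psi_{\nu\nu}$ and $\psi_{\tau\tau}$ be the values of the Hessian form
of $\psi$ on unit vectors parallel and perpendicular to $\nabla\psi$, and
put
\begin{equation}
Q_k\psi=(k^2+|\nabla\psi|^2)\psi_{\tau\tau}+|\nabla\psi|^2\psi_{\nu\nu}
=k^2\psi_{\tau\tau}+|\nabla\psi|^2\Delta\psi . \label{Q}
\end{equation}
Up to a positive factor, this is the Euler--Lagrange operator of
\eqref{energy}.

\begin{lemma}[The minimizer]\label{min}
Let $\varphi$ be the minimizer for $t>0$ and $k\ge0$, and let $w=\varphi$
or $w=-\varphi$.

{\rm(a)} $0\le\varphi\le t$, and $\varphi$ is continuous on $\R^2$. Its
modulus of continuity depends only on an upper bound for $I(t,k)$ and a
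lower bound for the diameter of $\Omega$.

{\rm(b)} If $V$ is bounded and open, $a$ is affine, and $w\ge a$ on
$\partial V\cup(V\setminus K)$, then $w\ge a$ in $V$.

{\rm(c)} $w\in C^1(K)$. Where $\nabla w\ne0$, $w$ is smooth and $Q_kw=0$.

{\rm(d)} Suppose $\Omega'$ is replaced by Jordan domains exhausting it, or
that one or both plates are replaced by Jordan plates exhausting their
interiors. Then the corresponding values of $I$ converge to $I(t,k)$, and
those of $T/(n+k)$ converge uniformly.
\end{lemma}

\begin{proof}
(a) Truncation gives $0\le\varphi\le t$. We have
$\int|\nabla\varphi|^2\le2\pi I$. By the Courant--Lebesgue lemma, about any
point there is a circle with radius between $r$ and $\sqrt r$ on which
$\varphi$ has oscillation $O(|\log r|^{-1/2})$. If $r$ is small and the
enclosed disk meets a plate, so does the circle. Truncating $\varphi$ in the
disk to its range on the circle therefore preserves admissibility, and it
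does not increase the energy. By uniqueness, the same oscillation bound
holds in the disk.

(b) The open set $V'=\{x\in V:w<a\}$ lies in $K$, and $w=a$ on its boundary.
If it is nonempty, the mean of $\nabla w$ over $V'$ is $\nabla a$. By
Jensen's inequality, replacing $w$ by $a$ on $V'$ does not increase the
energy, contrary to uniqueness.

(c) We use the following estimate of De Silva and Savin
\cite[Theorem~1.2]{ds}. Let $F$ be smooth and strictly convex on $\R^2$, and
let $O_j$ be increasing open sets on which $D^2F>1/j$, covering all but
finitely many points of $\{|p|\le M\}$. Then for a minimizer of
$\int F(\nabla v)$ with $|\nabla v|\le M$, the gradient has an interior
modulus of continuity depending only on the sets $O_j$, on $M$, and on
$\sup_{|p|\le M}|\nabla F|$.

Take $F_\eps(p)=W_k(\sqrt{\eps^2+|p|^2})$ with $0<\eps\le1$. Then
$D^2F_\eps(p)\ge W_k''(|p|)>0$ for $p\ne0$, and $D^2F_\eps$ is bounded above
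and below for $|p|\ge1$, uniformly in $\eps$. The minimizers $\varphi_\eps$
are smooth in $K$, and for each unit vector $e$ the function
$(\partial_e\varphi_\eps-1)_+$ is a subsolution of a uniformly elliptic
equation in divergence form. Thus $\nabla\varphi_\eps$ is locally bounded
uniformly in $\eps$, and by the estimate just quoted it is locally
equicontinuous. Since $\varphi_\eps\to\varphi$ weakly, $\varphi\in C^1(K)$.
The rest is standard elliptic regularity.

(d) In the first case, convergence of $I$ follows from the definition of
admissibility. In the second, the new minima are at most $I(t,k)$. By (a),
a subsequence of the minimizers converges uniformly, and weakly in $H^1$, to
a continuous function with the values $t$ and $0$ on the original plates.
Such a function is admissible, so lower semicontinuity gives the reverse
inequality in the limit. The assertion about $T$ follows from the remarks
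after \eqref{Tdef}.
\end{proof}

The next lemma is where the topology of the condenser is essential.

\begin{lemma}[No straight valleys]\label{valley}
Let $w=\pm\varphi$ be as in Lemma~\ref{min}, and let $\sigma\subset K$ be a
closed line segment. If $w\ge c$ in a neighborhood of $\sigma$ and $w>c$ at
both endpoints, then $w>c$ on $\sigma$.
\end{lemma}

\begin{proof}
Suppose $w(x_0)=c$ with $x_0\in\sigma$. Call the plates {\em high} and
{\em low} according to the value of $w$ on them. Choose $c'>c$ smaller than
the values of $w$ at both endpoints. By Lemma~\ref{min}(b), applied to $-w$,
every component of $\{w>c'\}$ meets the high plate. That plate is connected,
so $\{w>c'\}$ is connected. It therefore contains a simple polygonal arc
$\gamma$ that joins points $p,q\in\sigma$ on opposite sides of $x_0$ and is
otherwise disjoint from $\sigma$.

The Jordan curve $\gamma\cup[p,q]$ misses the low plate, which is also
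connected. Let $J$ be the side of this curve that does not contain the low
plate. Choose coordinates in which $\sigma$ lies on the axis $x_2=0$ and $J$
adjoins $(p,q)$ from above. Let $V$ be the union of $J$ and the rectangle
$(p,q)\times(-\rho,0]$. We take $\rho$ so small that the closed rectangle
lies in $K\cap\{w\ge c\}$, with $w>c'$ on its vertical sides. If $J$ is
unbounded, then the outer plate is the high one, and we intersect $V$ with a
large disk.

Now $w\ge c$ on the bottom of the rectangle, and $w>c'$ on the rest of
$\partial V$ and on $V\setminus K$. For small $\delta>0$, Lemma~\ref{min}(b)
gives $w\ge c+\delta(x_2+\rho)$ in $V$. At $x_0$ this is a contradiction.
\end{proof}

\section{Exponential weights and determinants}\label{sec:det}

From now on we work along a sequence of parameters with
\begin{equation}
\lambda\to\infty,\qquad k\ge1,\qquad k/\lambda\to\kappa\in[0,\infty).
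\label{seq}
\end{equation}
Constants are independent of $\lambda$ and $k$, and unmarked norms are $L^2$
norms or operator norms on $L^2$.

It is convenient to place our domains in a square torus $\T$. Fix a large
$b_0$, and choose the side length $b\in[b_0,2b_0]$ so that $(kb/2\pi)^2$ is
half an odd integer. The eigenvalues of $-\Delta$ on $\T$ are integer
multiples of $(2\pi/b)^2$. Hence the self-adjoint operators
\[
P=-\Delta-k^2,\qquad G=P^{-1}
\]
satisfy $\|G\|\le C$ and $\|G\|_{L^2\to L^\infty}\le C\lambda^2$. All
weights $\varphi$ will be real, independent of $\lambda$, and supported in
the interior of the square of side $b_0$. For an operator $A$ we write
\[
A_\varphi=e^{\lambda\varphi}Ae^{-\lambda\varphi},\qquad
D(A)=\sum_{j\ge1}\log^+s_j(A),
\]
where in the second formula $A$ is compact, with singular values
$s_1\ge s_2\ge\cdots$.

\begin{theorem}[A Szeg\H{o} formula]\label{szego}
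If $\varphi$ is smooth, then
\begin{equation}
\lambda^{-2}D(G_\varphi)\to\int W_\kappa(|\nabla\varphi|)\,dx ,
\label{sz}
\end{equation}
and $G_\varphi$ has $o(\lambda^2)$ singular values greater than $1$.
\end{theorem}

The regularized determinant in the proof is a standard tool for
non-self-adjoint operators \cite{hs}. The final integral is a continuous
analogue of the Ronkin function that appears in the theory of dimers
\cite{kos}.

\begin{proof}
{\em Step 1: an operator with a determinant.}
Let $E=\exp(-\mu P/\lambda^2)$. At the frequency $\lambda\zeta$, its Fourier
multiplier is
\[
e(\zeta)=\exp\bigl(-\mu(\zeta\cdot\zeta-k^2/\lambda^2)\bigr).
\]
Put $a=1+\max|\nabla\varphi|$. We fix $\mu>0$ so small that in the tube
$|\Im\zeta|\le2a$ we have $e(\zeta)=1$ only when
$\zeta\cdot\zeta=k^2/\lambda^2$. This is possible because $|e(\zeta)|=1$
confines $\zeta$ to a bounded part of the tube. The operator
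$M=1-E_\varphi$ has the Fredholm determinant $\det M=\det(1-E)\ne0$, which
does not depend on $\varphi$.

We have the identities
\[
G=A(1-E)^{-1},\qquad (1-E)^{-1}=1+\mu^{-1}\lambda^2GB,
\]
where $A=\int_0^{\mu/\lambda^2}e^{-sP}ds$ and $B=\beta(\mu P/\lambda^2)$
with $\beta(z)=z/(e^z-1)$. The Gaussian form of the heat kernel gives
$\|A_\varphi\|\le C\lambda^{-2}$. The multiplier of $B$ is holomorphic and
rapidly decreasing in the tube. Its kernel, before periodization, is
therefore $O(\lambda^2e^{-a\lambda|x|})$, and so $\|B_\varphi\|\le C$. If
$\tau_1\le\tau_2\le\cdots$ are the min-max values of $(M^*M)^{1/2}$, we
conclude that
\begin{equation}
s_j(G_\varphi)\le C\lambda^{-2}\tau_j^{-1},\qquad
\tau_j^{-1}\le1+C\lambda^2s_j(G_\varphi). \label{tau}
\end{equation}
Let $\delta=\lambda^{-1/12}$, let $N$ be the number of $\tau_j<\delta$, and
let $g_0(s)=\log\max(s,\delta^2)$. By \eqref{tau}, for large $\lambda$ at
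most $N$ singular values of $G_\varphi$ exceed $1$, and
\begin{align}
D(G_\varphi)&=\sum_{\tau_j<\delta}\log(\delta/\tau_j)+O(N\log\lambda)
\notag\\
&=\tfrac12\tr g_0(M^*M)-\log|\det(1-E)|+O(N\log\lambda). \label{Dtr}
\end{align}

{\em Step 2: a trace formula.}
Write $m(x,\xi)=1-e(\xi+i\nabla\varphi(x))$. We claim that for Lipschitz $g$
with $g(1)=0$,
\begin{equation}
\tr g(M^*M)=\Bigl(\frac\lambda{2\pi}\Bigr)^2\iint g(|m|^2)\,dx\,d\xi
+O\bigl(\operatorname{Lip}(g)\lambda^{7/4}\bigr). \label{trace}
\end{equation}
Take $\chi\in C_c^\infty(\R^2)$ with $\|\chi\|=1$, and consider the wave
packets
\[
v(y)=v_{x,\xi}(y)=\lambda^{1/2}\chi(\lambda^{1/2}(y-x))\,
e^{i\lambda\xi\cdot(y-x)},\qquad x\in\T,\ \xi\in\R^2 .
\]
By Plancherel's theorem they resolve the identity with respect to the
measure $(\lambda/2\pi)^2dx\,d\xi$. We have
\[
E_\varphi v(y)=\frac{e^{\mu k^2/\lambda^2}}{4\pi\mu}\int_{\R^2}
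e^{-|z|^2/4\mu}\,e^{\lambda(\varphi(y)-\varphi(y-z/\lambda))}\,
v(y-z/\lambda)\,dz .
\]
On the support of the integrand the second exponent is
$z\cdot\nabla\varphi(x)+O(\lambda^{-1/2}(1+|z|^2))$, and its modulus is at
most $a|z|$. Also $v(\cdot-z/\lambda)$ differs from $e^{-i\xi\cdot z}v$ by
$O(\lambda^{-1/2}|z|)$ in $L^2$. Thus $\|(M-m)v\|=O(\lambda^{-1/2})$.
Integration by parts in $z$ gives the second bound
$\|(M-m)v\|=O((1+|\xi|)^{-6})$. The same estimates hold for
$M^*=1-E_{-\varphi}$ and $\overline m$. Taking geometric means, we obtain
\[
\|(M^*M-|m|^2)v\|\le C\lambda^{-1/4}(1+|\xi|)^{-3}.
\]
By the spectral theorem, $|\langle g(M^*M)v,v\rangle-g(|m|^2)|$ is at most
$\operatorname{Lip}(g)$ times the left side. Integration gives
\eqref{trace}.

For $\tau\le\frac12$, the inequality $|m|\le\tau$ confines $|\xi|^2$ to an
interval of length $O(\tau)$ for each $x$. The set $\{|m|\le\tau\}$ thus has
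volume $O(\tau)$. Applying \eqref{trace} to the piecewise linear function
equal to $1$ on $[0,\delta^2]$ and to $0$ beyond $2\delta^2$, we find
$N=O(\delta\lambda^2)$. The same volume bound shows that replacing $g_0$ by
$\log$ changes the integral in \eqref{trace} by $O(\delta)$. Now subtract
from \eqref{Dtr} the same formula with $\varphi=0$. The determinants cancel,
and $D(G)=O(\delta\lambda^2)$ since $\|G\|\le C$. This leaves
\begin{equation}
\lambda^{-2}D(G_\varphi)=\frac1{4\pi^2}\iint
\log\left|\frac{1-e(\xi+i\nabla\varphi(x))}{1-e(\xi)}\right|d\xi\,dx+o(1).
\label{ronkin}
\end{equation}

{\em Step 3: Jensen's formula.}
Write $\kappa'=k/\lambda$, and rotate so that $\nabla\varphi(x)=(s,0)$. For
fixed $\xi_2$, the function $z\mapsto1-e(z,\xi_2)$ tends rapidly to $1$ at
the ends of the strip $|\Im z|\le a$. Its only zeros in the strip are
$\pm(\kappa'^2-\xi_2^2)^{1/2}$. The integral of its log-modulus along
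$\Im z=s$ is an even function of $s$, whose second derivative is $2\pi$
times the counting measure of the imaginary parts of these zeros. The inner
integral in \eqref{ronkin} is therefore
\[
2\pi\int_{\R}\Bigl(s-(\xi_2^2-\kappa'^2)_+^{1/2}\Bigr)_+d\xi_2 .
\]
This vanishes at $s=0$ and has derivative $4\pi\sqrt{\kappa'^2+s^2}$, so it
equals $4\pi^2W_{\kappa'}(s)$.
\end{proof}

For the lower bound in Theorem~\ref{main}, we need to allow nonsmooth
weights, and we need to know that most of $D(G_\varphi)$ comes from singular
values that are exponentially large.

\begin{lemma}[Raising the threshold]\label{robust}
Let $\varphi\in H^1$ be continuous. For every $\eta>0$ there is an $\eps>0$
such that
\[
\liminf\lambda^{-2}D(e^{-\eps\lambda}G_\varphi)\ge
\int W_\kappa(|\nabla\varphi|)\,dx-\eta .
\]
\end{lemma}

\begin{proof}
The product $s_1\cdots s_j$ is the norm of the $j$th exterior power of
$G_\varphi$. Its logarithm is convex in $\varphi$ by the three lines
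theorem, since imaginary weights act unitarily. Taking the maximum over
$j\ge0$ shows that $D(e^{-\eps\lambda}G_\varphi)$ is convex in $\varphi$. It
is also invariant under translations of $\varphi$ and continuous in the
supremum norm. Hence it does not increase when $\varphi$ is mollified.
Mollification changes the energy arbitrarily little, so we may assume that
$\varphi$ is smooth.

Let $N(a)$ be the number of singular values of $G_\varphi$ greater than
$e^a$. We shall show that for some constant $a_0$,
\begin{equation}
N(a)\le C\lambda^{3/2}a^{-1/2},\qquad a_0\le a\le\lambda . \label{count}
\end{equation}
Together with $N(0)=o(\lambda^2)$, this gives
\[
D(G_\varphi)-D(e^{-\eps\lambda}G_\varphi)=\int_0^{\eps\lambda}N(a)\,da
\le C\sqrt\eps\,\lambda^2+o(\lambda^2),
\]
and the lemma then follows from Theorem~\ref{szego}.

Let $r=c\sqrt{a/\lambda}$ with $c$ small. Cover $\T$ by $O(r^{-2})$ disks
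$B_i$ of radius $r$ whose doubles $2B_i$ have bounded overlap. On $2B_i$,
$\varphi$ is within $Cr^2$ of an affine function $\varphi_i$. A constant
coefficient operator with principal part $-\Delta$ has a right inverse on
$L^2$ of a disk of radius at most $1$, with a bound independent of the lower
order terms \cite{horm}. We apply this to
$e^{\lambda\varphi_i}Pe^{-\lambda\varphi_i}$. Given $f\in L^2(\T)$, we can
then split $u=Ge^{-\lambda\varphi}f$ on $2B_i$, linearly in $f$, as
\[
u=u_i+h_i,\qquad Ph_i=0,\qquad
\|e^{\lambda\varphi}u_i\|_{2B_i}\le Ce^{C\lambda r^2}\|f\|_{2B_i}.
\]
Require the Fourier--Bessel coefficients of each $h_i$, about the center of
$B_i$, to vanish for all orders $|j|\le C_1\lambda r$. This imposes
$O(\lambda/r)$ linear conditions on $f$. Bessel's equation implies
$xJ_j'(x)/J_j(x)\ge\sqrt{j^2-x^2}$ for $0<x<j$. For large $C_1$ we therefore
have $\|h_i\|_{B_i}\le2^{-C_1\lambda r/2}\|h_i\|_{2B_i}$, and hence
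\[
\|e^{\lambda\varphi}h_i\|_{B_i}\le
e^{-\lambda r}\|e^{\lambda\varphi}h_i\|_{2B_i}.
\]
Summing squares over $i$ gives
\[
\|e^{\lambda\varphi}u\|\le Ce^{C\lambda r^2}\|f\|
+Ce^{-\lambda r}\|e^{\lambda\varphi}u\|.
\]
Since $\lambda r\to\infty$, the last term can be absorbed. For suitable $c$
and $a_0$ we obtain $\|G_\varphi f\|\le e^a\|f\|$ on a subspace of
codimension $O(\lambda/r)$, which is \eqref{count}.
\end{proof}

\section{A two-constants theorem}\label{sec:two}

Bounds for an analytic function on the two boundaries of an annular region
are interpolated inside by harmonic measure. We now show that for Helmholtz
solutions, the minimizer of \eqref{energy} plays this role. For a sequence
of functions $u=u_\lambda$, define the upper semicontinuous {\em growth
function}
\[
\ell_u(x)=\lim_{r\to0}\ \limsup_{\lambda\to\infty}\
\lambda^{-1}\log\|u\|_{B(x,r)} .
\]
In what follows, $u$ is locally in $H^2$ and $\ell_u$ is bounded above. The
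next two lemmas describe $\ell_u$ where it has a nonzero slope and where it
has a local maximum.

\begin{lemma}[Evanescent waves]\label{carleman}
Let $\psi$ be smooth, and suppose $\ell_u-\psi$ has a local maximum at a
point $x_0$ where $\nabla\psi\ne0$ and $\ell_{Pu}<\ell_u$. Then
$Q_\kappa\psi(x_0)\ge0$.
\end{lemma}

\begin{proof}
Suppose $Q_\kappa\psi(x_0)<0$. Adding a constant and a small multiple of
$|x-x_0|^2$ to $\psi$, we may assume that $\ell_u=\psi$ at $x_0$ and
$\ell_u<\psi$ at all other nearby points. The operator
$\lambda^{-2}P_{-\psi}$ has the semiclassical symbol
$p=(\xi-i\nabla\psi)^2-k^2/\lambda^2$. This vanishes when
$\xi\perp\nabla\psi$ and $|\xi|^2=k^2/\lambda^2+|\nabla\psi|^2$. At such
points near $x_0$,
\[
\{\Re p,\Im p\}=-4\psi''(\xi,\xi)-4\psi''(\nabla\psi,\nabla\psi)
=-4Q_{k/\lambda}\psi\ge c>0 .
\]
Under this condition the Carleman estimate \cite[section~7.2]{zworski}
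asserts that
\[
\lambda^{3/2}\|e^{-\lambda\psi}v\|\le C\|e^{-\lambda\psi}Pv\|
\]
for large $\lambda$ and all $v\in H^2$ supported in a fixed small disk about
$x_0$. Take $v=\chi u$, where $\chi$ is a cutoff with small support, equal
to $1$ near $x_0$. The term $\chi Pu$ contributes an exponentially small
amount, since $\ell_{Pu}<\psi$ near $x_0$. So does $[P,\chi]u$, by
Caccioppoli's inequality, since it is supported where $\ell_u<\psi$. Hence
$\ell_u(x_0)<\psi(x_0)$, a contradiction.
\end{proof}

Part (b) of the following lemma is a form of the propagation of analytic
singularities \cite{sj}. For \eqref{helm} it has a short direct proof.

\begin{lemma}[Rays]\label{rays}\leavevmode

{\rm(a)} If $Pu=0$ and $|u|\le1$ in $B(x,\rho)$, then the holomorphic
extension of $u$ to $\mathbb C^2$ is defined at $x+iy$ for $|y|\le\rho/4$,
and $|u(x+iy)|\le C_\rho\,k\,e^{k|y|}$.

{\rm(b)} Let $\kappa>0$. Suppose that on an open set $V$ we have
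$\ell_u\le c$ and $\|Pu\|_V\le e^{\lambda c'}$ with $c'<c$. If
$\ell_u(x_0)=c$ for some $x_0\in V$, then there is a line through $x_0$
along which $\ell_u=c$, in both directions, until it leaves $V$.
\end{lemma}

\begin{proof}
(a) Let $\chi\in C_c^\infty(B(x,\rho))$ equal $1$ on $B(x,\rho/2)$. Then
\begin{equation}
\chi u=\tfrac i4H_0(k|\cdot|)*P(\chi u),\qquad
\|P(\chi u)\|\le Ck, \label{green}
\end{equation}
and $P(\chi u)$ vanishes on $B(x,\rho/2)$. For real $x'$ outside this disk,
the complex distance $r=((x+iy-x')^2)^{1/2}$ satisfies $\Re r\ge\rho/4$ and
$|\Im r|\le|y|$. Hence $|H_0(kr)|\le C_\rho e^{k|y|}$.

(b) Subtracting $G(1_VPu)$ from $u$ changes neither the bound $\ell_u\le c$
nor the set where equality holds. We may thus assume $Pu=0$ in $V$, and
after scaling, $c=0$. By interior estimates, $|u|\le e^{o(\lambda)}$ locally
uniformly in $V$. By (a) and Hartogs's lemma, the function
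\[
q(z)=\limsup_{\lambda\to\infty,\ z'\to z}k^{-1}\log|u(z')|
\]
is plurisubharmonic in a complex neighborhood of $V$. It satisfies
$q(x+iy)\le|y|$, and $\ell_u=\kappa q$ on $V$. The mean value formula for
\eqref{helm}, continued to a small imaginary radius $i\rho$, reads
\[
\frac1{2\pi}\int_{|\theta|=1}u(x+i\rho\theta)\,d\theta=J_0(ik\rho)\,u(x).
\]
Since $q(x_0)=0$ and $J_0(ik\rho)=e^{k\rho+o(k)}$, there is a unit vector
$\theta$ with $q(x_0+i\rho\theta)=\rho$. For $\Im\zeta>0$, the function
$q(x_0+\zeta\theta)-\Im\zeta$ is subharmonic and nonpositive where it is
defined. It vanishes at $\zeta=i\rho$, and hence on the whole component of
its domain containing that point. This component borders the maximal real
interval about $0$ on which $x_0+\zeta\theta\in V$. By upper semicontinuity,
$q(x_0+\zeta\theta)=0$ on that interval.
\end{proof}

\begin{theorem}[Two-constants theorem]\label{twoconst}
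Let $\varphi$ be the minimizer for $I(t,\kappa)$, $t>0$, and let
$w=\pm\varphi$. Let $U$ be the complement in $\T$ of a fixed compact subset
of $K$, and let $\eps>0$. Then for large $\lambda$ and all $u\in H^2(\T)$,
\begin{equation}
\|e^{-\lambda w}u\|\le e^{\eps\lambda}
\bigl(\|e^{-\lambda w}u\|_U+\|e^{-\lambda w}Pu\|\bigr). \label{tc}
\end{equation}
\end{theorem}

The translation argument in the proof is borrowed from comparison theorems
for degenerate elliptic equations \cite{barles}.

\begin{proof}
If not, there is a subsequence along which the left side equals
$e^{\eps\lambda}$ and the two norms on the right are at most $1$. With
$\ell=\ell_u$, we then have
\[
\max_{\overline K}(\ell-w)=\eps,\qquad \ell\le w\hbox{ on }U,\qquad
\ell_{Pu}\le w .
\]
Choose $r>0$ smaller than the distance from $K\setminus U$ to the plates,
and so small that $|w(x+h)-w(x)|\le\eps/4$ for $|h|\le r$. For $|h|<r$, put
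\[
M(h)=\max_{x\in\overline K}\bigl(\ell(x)-w(x+h)\bigr).
\]
At any maximizing point $x$ we have $\ell(x)\ge w(x)+\eps/2$, so
$x\in K\setminus U$. By Lemma~\ref{min}(c), $M$ is Lipschitz.

We claim that $M$ is constant. Otherwise it has a nonzero gradient at some
$h$, and then $\nabla w(x+h)=-\nabla M(h)\ne0$ at every maximizing point
$x$. On a compact neighborhood $Z$ of the set of these points, $w(\cdot+h)$
is a smooth solution of $Q_\kappa w=0$ with nonvanishing gradient. The
linearization of $Q_\kappa$ about it is uniformly elliptic and has no term
of order zero. Therefore
\[
\psi(x)=w(x+h)-\delta e^{\alpha x_1}
\]
satisfies $Q_\kappa\psi<0$ and $\nabla\psi\ne0$ on $Z$, if we take first
$\alpha$ large and then $\delta>0$ small. For small $\delta$, the maximum of
$\ell-\psi$ over $Z$ is attained at an interior point where $\ell>w$. This
contradicts Lemma~\ref{carleman}.

Thus $M\equiv\eps$, which means that
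\begin{equation}
\ell(x)\le w(x+h)+\eps,\qquad x\in\overline K,\ |h|<r. \label{shift}
\end{equation}
Take $x_0\in K$ with $\ell(x_0)=w(x_0)+\eps$, and put $c=w(x_0)$. By
\eqref{shift}, $w$ has a local minimum at $x_0$. If $\kappa=0$ this is
impossible, since $w$ is then harmonic and nonconstant in $K$.

If $\kappa>0$, let $V$ be the set of points of $K$ at distance less than $r$
from $\{w\le c\}$. On $V$ we have $\ell\le c+\eps$ by \eqref{shift}, and
also $w\le c+\eps/4$. Lemma~\ref{rays}(b) gives a segment
$\sigma\subset\overline V$ through $x_0$, with both endpoints on
$\partial V$, on which $\ell\ge c+\eps$. (At the endpoints this holds by
upper semicontinuity.) Since $\ell>w$ on $\sigma$, the segment lies in
$K\setminus U$. Its endpoints are therefore at distance $r$ from
$\{w\le c\}$, so $w>c$ there. Finally, \eqref{shift} shows that $w\ge c$
within distance $r$ of $\sigma$. Lemma~\ref{valley} now gives $w(x_0)>c$, a
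contradiction.
\end{proof}

\section{The optimal rate}\label{sec:proof}

We can now prove Theorem~\ref{main}. Along a sequence \eqref{seq}, put
\[
F_\lambda(t)=\lambda^{-2}\sum_{j\ge0}\log^+\bigl(e^{\lambda t}d_j(k)\bigr).
\]
We shall show that for each $t\ge0$,
\begin{equation}
F_\lambda(t)\to I(t,\kappa). \label{F}
\end{equation}
Both sides vanish at $t=0$, so assume $t>0$.

{\em Upper bound.}
Let $t'>t$, and let $\varphi\in C_c^\infty(\Omega')$ equal $t'$ on an open
set $U_1\supset\Oc$. Let $U_0=\T\setminus\operatorname{supp}\varphi$ and
$A=1_{U_1}G1_{U_0}$. Choose $\chi\in C_c^\infty(\Omega')$ equal to $1$ near
the support of $\varphi$. If $u$ is a solution in $\Omega'$ with $|u|\le1$,
then $f=P(\chi u)$ is supported in $U_0$, $\|f\|\le C\lambda$, and $u=Af$ on
$U_1$. Every function in the range of $A$ solves \eqref{helm} in $U_1$, so
its maximum on $\Oc$ is at most $\lambda^C$ times its $L^2$ norm. Truncating
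the singular value decomposition of $A$ gives, with a new $C$,
\[
d_j(k)\le\lambda^Cs_{j+1}(A)\le\lambda^Ce^{-\lambda t'}s_{j+1}(G_\varphi).
\]
Thus $F_\lambda(t)\le\lambda^{-2}D(G_\varphi)$ for large $\lambda$. Apply
Theorem~\ref{szego}, take the infimum over $\varphi$, and let $t'$ decrease
to $t$. This yields $\limsup F_\lambda(t)\le I(t,\kappa)$.

{\em Lower bound.}
Replace both plates by Jordan plates contained in their interiors, and let
$\varphi$ be the minimizer of height $t$, with wavenumber $\kappa$, for this
larger condenser. Given $\eps>0$, choose neighborhoods $U_1$ and $U_0$ of
its inner and outer plates such that
\[
U_1\subset\Omega\cap\{\varphi>t-\eps\},\qquad
U_0\subset\{\varphi<\eps\}\setminus\overline{\Omega'} .
\]
Since $0\le\varphi\le t$ and $\|G\|\le C$, the operators $1_{U_0}G_\varphi$
and $1_{U_1}G_{-\varphi}$ have norms at most $Ce^{\eps\lambda}$. Apply
Theorem~\ref{twoconst} with $U=U_0\cup U_1$, $w=\mp\varphi$, and
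$u=Ge^{\mp\lambda\varphi}f$. For all $f$ we obtain
\begin{align*}
\|G_\varphi f\|&\le e^{\eps\lambda}\|1_{U_1}G_\varphi f\|
+Ce^{2\eps\lambda}\|f\|,\\
\|G_{-\varphi}f\|&\le e^{\eps\lambda}\|1_{U_0}G_{-\varphi}f\|
+Ce^{2\eps\lambda}\|f\|.
\end{align*}
By the min-max principle, the first inequality bounds the singular values of
$G_\varphi$ in terms of those of $1_{U_1}G_\varphi$. The adjoint of this
operator is $G_{-\varphi}1_{U_1}$, to which the second inequality applies.
Together they give
\[
s_j(G_\varphi)\le e^{(t+2\eps)\lambda}s_j(1_{U_1}G1_{U_0})
+Ce^{3\eps\lambda}.
\]
If $\|f\|\le1$, then $G1_{U_0}f$ is a solution in $\Omega'$ bounded by
$C\lambda^2$. Hence $s_{j+1}(1_{U_1}G1_{U_0})\le C\lambda^2d_j(k)$, and for
large $\lambda$,
\[
e^{-4\eps\lambda}s_{j+1}(G_\varphi)\le
\max\bigl(1,e^{\lambda t}d_j(k)\bigr),\qquad j\ge0 .
\]
It follows that
$F_\lambda(t)\ge\lambda^{-2}D(e^{-4\eps\lambda}G_\varphi)$. Since $\eps$ is
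arbitrary, Lemma~\ref{robust} shows that $\liminf F_\lambda(t)$ is at least
the energy of $\varphi$. By Lemma~\ref{min}(d), this energy can be made
arbitrarily close to $I(t,\kappa)$. This proves \eqref{F}.

{\em Conclusion.}
Take any sequence of pairs $(n,k)$ with $\lambda=n+k\to\infty$, and pass to
a subsequence with $n/\lambda\to\nu$ and $k/\lambda\to\kappa$. The widths
$d_j(k)$ are nonincreasing and at most $1$. The concave function
$nt/\lambda-F_\lambda(t)$ is therefore maximal at
$t=-\lambda^{-1}\log d_n(k)$. By \eqref{F}, these maximizers converge to
$T(\nu,\kappa)$, which is also the limit of $T(n,k)/\lambda$. This
establishes \eqref{rate}. \qed

\section{Approximation by point sources}\label{sec:sources}

The definition \eqref{width} allows arbitrary basis functions. We now show
that nothing is lost on the exponential scale by using point sources.

\begin{theorem}[Point sources are optimal]\label{sources}\leavevmode

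{\rm(a)} Let $\eps>0$. For all sufficiently large $n+k$, there are points
$y_1,\dots,y_n\in K$ within distance $\eps$ of $\Gamma'$ with the following
property. For every solution $u$ in $\Omega'$ with $|u|\le1$, there are
coefficients $|c_j|\le C_\eps k$ such that
\[
\max_{x\in\Oc}\Bigl|u(x)-\sum_{j=1}^nc_jH_0(k|x-y_j|)\Bigr|
\le\exp\bigl(-T(n,k)+\eps(n+k)\bigr).
\]

{\rm(b)} As $n+k\to\infty$, the error of the best rank $n$ approximation of
the Hankel kernel is
\[
\inf_{a_j,b_j}\ \sup_{x\in\Oc,\ y\notin\Omega'}
\Bigl|H_0(k|x-y|)-\sum_{j=1}^na_j(x)b_j(y)\Bigr|
=\exp\bigl(-T(n,k)+o(n+k)\bigr).
\]
\end{theorem}

Since the kernel is symmetric, (b) also gives the optimal rate for exterior
problems, in which a field radiated from $\Oc$ is observed outside
$\Omega'$. The selection of points in (a) uses a maximal volume argument
familiar from reduced basis methods \cite{binev}.

\begin{proof}
(a) Choose a Jordan domain $\Omega''\supset\Oc$, with closure in $\Omega'$,
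that contains all points of $\Omega'$ at distance at least $\eps$ from
$\Gamma'$. By Theorem~\ref{main} and Lemma~\ref{min}(d), we can arrange that
for large $n+k$ the $n$th width for the pair $\Omega,\Omega''$ is less than
$\eta=\exp(-T(n,k)+\eps(n+k)/2)$. Let $\chi\in C_c^\infty(\Omega')$ equal
$1$ near $\overline{\Omega''}$, and let $Y$ be the support of $\nabla\chi$.

The functions $g_y=H_0(k|\cdot-y|)$, $y\in Y$, are uniformly bounded
solutions in $\Omega''$. So there are functions $v_y$, all in one
$n$-dimensional space, with $|g_y-v_y|\le C\eta$ on $\Oc$. Among the $v_y$,
choose a basis $\{v_{y_j}\}$ of their span whose determinant has at least
half the largest possible modulus. By Cramer's rule,
$v_y=\sum c_j(y)v_{y_j}$ with $|c_j(y)|\le2$. Consequently
\[
\Bigl|g_y-\sum c_j(y)g_{y_j}\Bigr|\le C(2n+1)\eta\quad\hbox{on }\Oc .
\]
As in \eqref{green}, $u$ is an integral of the functions $g_y$ against a
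density of $L^1$ norm at most $Ck$. The assertion follows by convexity.

(b) Call the left side $r_n$. The functions $g_y$ with $y\notin\Omega'$ are
uniformly bounded on $\Omega''$, so $r_n\le C\eta$. In the other direction,
apply \eqref{green} in a Jordan domain containing $\overline{\Omega'}$, with
a cutoff equal to $1$ near $\overline{\Omega'}$. This shows that the $n$th
width for that domain is at most $Ckr_n$. Theorem~\ref{main} and
Lemma~\ref{min}(d) complete the proof.
\end{proof}

\section{Fourier--Bessel series on a domain with an inlet}\label{sec:inlet}

It remains to examine the first expansion in \eqref{two}. After a rigid
motion and a scaling, we say that $\Omega$ has an {\em inlet of length}
$L\ge1$ if it contains all points within distance $1/10$ of the top, bottom,
and right sides of the rectangle $[0,L+1]\times[-\frac12,\frac12]$, while
the point $y_0=(L,0)$ lies outside $\Oc$. Let $\mathcal B_m$ be the span of
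the functions $J_j(kr)e^{ij\theta}$, $|j|\le m$, in polar coordinates about
a point of $\Omega$. Choose $r_0$ and $r_1$ so that
$\{r\le r_0\}\subset\Omega\subset\{r<r_1\}$.

\begin{theorem}[Crowding at all frequencies]\label{inlet}
If $\Omega$ has an inlet of length $L$, then as $m+k\to\infty$,
\[
\inf_{p\in\mathcal B_m}\ \max_{x\in\Oc}\bigl|H_0(k|x-y_0|)-p(x)\bigr|
\ge\exp\bigl(-Cme^{-\pi L}\log(r_1/r_0)-o(m+k)\bigr),
\]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Put $\lambda=m+k$, pass to a subsequence along which $m/\lambda$ converges,
and fix $a>\lim(m/\lambda)\log(r_1/r_0)$. Suppose $p\in\mathcal B_m$ has
error $e^{-t}$ with $t\ge0$. Then $p$ is bounded on $\Omega$ uniformly in
$\lambda$.

{\em First we show that $p$ cannot be large deep in the inlet.}
For $j\ge0$, the first maximum of $|J_j|$ is its largest, and $J_j(x)/x^j$
decreases up to that point. Each Fourier mode of $p$ therefore grows by at
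most $(r_1/r_0)^m$ from the smaller disk to the larger. Thus $\ell_p\le a$
on the rectangle, and $\ell_p\le0$ on $\Omega$. For $0<\beta<\pi$, the
function
\[
\psi=4ae^{-\beta x_1}\cos\pi x_2
\]
majorizes $\ell_p$ on the boundary of the rectangle. In the interior we have
$\nabla\psi\ne0$ and $\Delta\psi<0$, and $\psi_{\tau\tau}\le0$ because
$\log\psi$ is concave. So $Q_\kappa\psi<0$, and Lemma~\ref{carleman} gives
$\ell_p\le\psi$. Letting $\beta\to\pi$, we find for large $\lambda$ that
\[
|p|\le e^A,\qquad A=6a\lambda e^{-\pi L},
\]
within distance $0.09$ of the segment $\{L\}\times[-\frac12,\frac12]$.

{\em Next we show that $p$ must be large there if the error is small.}
Continue $p(L,\zeta)$ to the complex rectangle $|\Re\zeta|<0.52$,
$1/200<\Im\zeta<1/80$. By Lemma~\ref{rays}(a) with $\rho=1/20$, the analytic
function
\[
g(\zeta)=e^{ik\zeta}\bigl(p(L,\zeta)-H_0(k\zeta)\bigr)
\]
is bounded there by $Cke^A$. The same lemma, applied to the approximation
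error, gives
\[
\bigl|e^{ik\zeta}\bigl(p(L,\zeta)-H_0(\pm k\zeta)\bigr)\bigr|\le Cke^{-t}
\qquad\hbox{for } |\Re\zeta\mp\tfrac12|<0.02 .
\]
The upper sign shows that $g$ is small at the right end of the rectangle. By
the classical two-constants theorem, $|g(\zeta_0)|\le Cke^{A-ct}$ at
$\zeta_0=-\frac12+\frac i{100}$, with an absolute constant $c\in(0,1)$. Now
use the lower sign, together with the identity
$H_0(-k\zeta)-H_0(k\zeta)=2J_0(k\zeta)$ for $\Im\zeta>0$. This gives
\[
|e^{ik\zeta_0}J_0(k\zeta_0)|\le Cke^{A-ct}.
\]
The left side is at least a positive multiple of $k^{-1/2}$ for $k\ge1$, by
the asymptotics of $J_0$ and the fact that its zeros are real. Hence
$ct\le A+O(\log\lambda)$, which proves the theorem.
\end{proof}

By contrast, suppose $\Gamma$ has finite length $|\Gamma|$ and $\Omega'$
contains the $\delta$-neighborhood of $\Omega$, with $\delta\le|\Gamma|$.
Take $\psi=(1-\operatorname{dist}(x,\Omega)/\delta)_+$ in
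Theorem~\ref{shape}(c). Together with Theorem~\ref{sources}, this shows that
\[
n=O\bigl(|\Gamma|(k+t/\delta)\bigr)
\]
point sources achieve accuracy $e^{-t}$ for all solutions bounded by $1$ in
$\Omega'$, once $k+t$ is large. Lengthening an inlet thus raises the cost of
point sources at most linearly. To reach a fixed exponent $t/k$, the cost of
Fourier--Bessel series rises exponentially.

\section{Discussion}

Theorems~\ref{main}, \ref{sources}, and~\ref{inlet} carry the condenser
bound and the crowding effect of \cite{tref} over to the Helmholtz equation,
and they identify the exact exponent in the regime where the number of
unknowns is comparable to the wavenumber.

Three limits of these results should be kept in mind. First, the error term
$o(n+k)$ does not resolve the narrow transition near $n=k\Lambda/\pi$.
Second, errors are measured relative to the size of $u$ in $\Omega'$. For
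the continuation of the solution of a boundary value problem, this size may
itself grow with $k$ and must be estimated separately. Third, our sources
are chosen independently of $u$. For rational functions with freely chosen
poles, the Gonchar--Stahl theorem doubles the exponent
\cite[Theorem~8]{tref}, and we have not addressed the Helmholtz analogue of
that effect.

The minimizer also suggests where the sources should go. Where
$\nabla\varphi\ne0$, the equation $Q_k\varphi=0$ says that locally there is
a conjugate function $\vartheta$ for which $\vartheta+i\varphi$ satisfies the
eikonal equation $(\nabla\vartheta+i\nabla\varphi)^2=k^2$. For $k=0$, equal
spacing in $\vartheta$ is Walsh's rule for placing poles. For $k>0$, it
corresponds to $\pi^{-1}\sqrt{k^2+|\nabla\varphi|^2}$ points per unit length
along a level curve of $\varphi$. It would be useful to know whether this
explicit rule can replace the maximal volume construction of
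section~\ref{sec:sources}.

\end{document}
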